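\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Hcal}{\mathcal{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Uniqueness of the Critical Catenoid in Every Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n\geq 3$, the critical catenoid is the only embedded free boundary minimal annulus in $B^n$. No symmetry is assumed. This follows from two results on immersed free boundary minimal annuli: each one lies in a four-dimensional ball, and each one is invariant under a reflection exchanging its boundary components. Both are proved by comparing the growth of an entire function with the density of its zeros.
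\end{abstract}
\maketitle

\section{Introduction}

Free boundary minimal disks in the unit ball are flat. This was shown by Nitsche \cite{Nitsche} in $B^3$ and by Fraser and Schoen \cite{FSdisk} in $B^n$ for every $n$. For the next topological type, Fraser and Li \cite{FL} conjectured that the critical catenoid is the only embedded free boundary minimal annulus in $B^3$.

The first results toward this conjecture assumed symmetry. McGrath \cite{McGrath} proved that an embedded free boundary minimal annulus in $B^n$, $n \geq 3$, is the critical catenoid if it is invariant under reflection through three orthogonal hyperplanes whose union does not contain its boundary. For $n=3$, Kusner and McGrath \cite{KM} and Seo \cite{Seo} weakened the hypothesis. The conjecture itself was recently proved by Parise and Zhu \cite{PZ} and, independently, by Chodosh and Gianocca \cite{CG}, and Zhao \cite{Zhao} has given a third proof. These arguments rest either on the two-piece property of Lima and Menezes \cite{LM} or on the eigenvalue estimate of \cite{FL}, and so are confined to codimension one. We remove the symmetry hypothesis from McGrath's theorem in all dimensions.

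\begin{theorem}
\label{Tmain}
Every embedded free boundary minimal annulus $\Sigma\subset B^n$, $n\geq 3$, is congruent to the critical catenoid in $B^3\subset B^n$.
\end{theorem}

Embeddedness is a weak condition in high codimension, and we use it only at the last step. Most of the work goes into two statements about immersions.

\begin{theorem}
\label{Tdim}
Every immersed free boundary minimal annulus in $B^n$ lies in a linear subspace of dimension at most $4$.
\end{theorem}

For a linear subspace $\Pi\subset\R^n$, let $R_\Pi$ be the map which is the identity on $\Pi$ and minus the identity on $\Pi^\perp$.

\begin{theorem}
\label{Tsym}
Let $X:(\R/2\pi\Z)\times[-T,T]\to B^n$ be a conformal free boundary minimal immersion. There is a two-dimensional subspace $\Pi$ such that $X(\theta,-t)=R_\Pi X(\theta,t)$.
\end{theorem}

Theorem \ref{Tsym}, and Theorem \ref{Tdim} applied to an orientation double cover, give the following.

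\begin{corollary}
The two boundary curves of an immersed free boundary minimal annulus in $B^n$ are congruent. An immersed free boundary minimal M\"obius band in $B^n$ lies in a subspace of dimension at most $4$.
\end{corollary}

These results are sharp. The immersed annuli of Fraser and Sargent \cite{FSa} span $\R^4$, so the dimension in Theorem \ref{Tdim} cannot be lowered. The immersed annuli of Fern\'andez, Hauswirth and Mira \cite{FHM} and of Kapouleas and McGrath \cite{KaM} show that Theorem \ref{Tmain} needs embeddedness even when $n=3$.

We do not use \cite{CG,PZ,Zhao}, so we also obtain a new proof of the Fraser--Li conjecture. Apart from classical facts, we rely only on the following result (Theorem 6.6, \cite{FS}), which is also the last step in \cite{McGrath}.

\begin{theorem}[Fraser--Schoen, \cite{FS}]
\label{TFS}
A free boundary minimal annulus in $B^n$ whose first nonzero Steklov eigenvalue equals $1$ is congruent to the critical catenoid.
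\end{theorem}

To prove Theorem \ref{Tdim}, we attach to the annulus a linear differential equation depending on a parameter $\lambda\in\C$. The free boundary condition allows solutions to be reflected across either boundary component, and the two reflections compose to a matrix $M(\lambda)\in SO(n+1,\C)$. A positivity argument produces so many zeros of the minors of $M-I$ that these minors can vanish at $\lambda=0$ to order at most $11$. Since $M=I+O(\lambda^2)$, this bounds the rank of $M-I$, and then $n$. Theorem \ref{Tsym} comes from a similar count for a Hill equation.

The reflections play the role of Sklyanin's $K$-matrices \cite{Sklyanin}, which Kilian and Smith \cite{KS} used to show that free boundary annuli of nonzero constant mean curvature in $B^3$ are of finite type. The identity behind them is a complexified form of the Darboux, or bicycle, transformation of curves; see \cite{BLPT}.

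Section \ref{Sprelim} collects preliminaries. Theorems \ref{Tdim}, \ref{Tsym} and \ref{Tmain} are proved in Sections \ref{Sdim}, \ref{Ssym} and \ref{Smain} respectively.

\section{Free Boundary Minimal Annuli in $B^n$ and Entire Functions}
\label{Sprelim}

\begin{definition}
Let $\Sigma$ be a compact surface with boundary. A minimal immersion $X:\Sigma\to B^n$, smooth up to the boundary, is a \emph{free boundary minimal immersion} if $|X|=1$ on $\partial\Sigma$ and the outward unit conormal there is $X$. It is \emph{full} if its image spans $\R^n$.
\end{definition}

A \emph{Steklov eigenfunction} with eigenvalue $\sigma$ is a nonzero harmonic function $v$ whose outward conormal derivative is $\sigma v$. The nonzero coordinate functions of $X$ have eigenvalue $1$, so the first nonzero eigenvalue satisfies $\sigma_1\leq 1$.

From now on $\Sigma$ is an annulus. Replacing $\R^n$ by the span of the image, we assume $X$ is full. By uniformization, $X$ is a conformal harmonic map on the strip $\{z=\theta+it:|t|\leq T\}$, with period $2\pi$. A prime denotes $\partial_\theta$, which on holomorphic functions is $d/dz$. A dot denotes the complex \emph{bilinear} extension of the Euclidean product. The map
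\[ \Phi=X_\theta-iX_t \]
is holomorphic and nowhere zero, and $\Phi\cdot\Phi=0$. On the line $t=\varepsilon T$, $\varepsilon=\pm1$, put
\[ \rho=\varepsilon|X_\theta|,\qquad \gamma=\frac{\rho'}{2\rho}-\frac{i\rho}{2}. \]
The free boundary condition then reads
\begin{equation}
\label{Efb}
|X|=1,\qquad \Phi=X'-i\rho X\qquad\text{on } t=\pm T.
\end{equation}
By fullness and \eqref{Efb}, no nonzero $e\in\R^n$ satisfies $\Phi\cdot e\equiv 0$.

The next lemma concerns the quartic differential used in \cite{FSdisk}.

\begin{lemma}
\label{Lhopf}
On the boundary, $N:=\Phi'-2\gamma\Phi$ is real and orthogonal to $X$ and $X'$. Moreover $\Phi'\cdot\Phi'\equiv a^2$ for a constant $a>0$, and $n\geq3$.
\end{lemma}
\begin{proof}
Let $\tau=X'/\rho$, and write $\tau'=-\rho X+N/\rho$ with $N$ real and orthogonal to $X$ and $\tau$. Differentiating $\Phi=\rho(\tau-iX)$ gives $\Phi'=2\gamma\Phi+N$. The periodic holomorphic function $\Phi'\cdot\Phi'$ therefore equals $|N|^2$ on the boundary, so it is a constant $a^2\geq 0$.

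If $a=0$, the plane spanned by $X$ and $\tau$ is constant along $t=T$, and $\Phi$ takes all its values in the complexification of this plane. Then $X$ immerses the annulus in a flat disk, taking boundary to boundary and interior to interior. Such a map is a covering, which is impossible. Hence $a>0$, and $X,\tau,N$ are independent.
\end{proof}

We use two standard facts about entire functions \cite{Levin}. An entire quotient of two entire functions of order at most $1/2$ has order at most $1/2$. Also, by the Phragm\'en--Lindel\"of principle:
\begin{itemize}
\item[(PL)] An entire function of order at most $1/2$ which is $O(|s|^m)$ on the imaginary axis is a polynomial of degree at most $m$. It vanishes identically if $m<0$.
\end{itemize}

\begin{lemma}
\label{Lproduct}
Let $L>0$ and $\delta\in\{\frac12,1\}$. Let $s_1,s_2,\dots$ be distinct positive zeros of a nonzero entire function of order at most $1/2$, and suppose $L\sqrt{s_j}\leq\pi(j+\delta)+O(s_j^{-1/2})$. Then $h(s)=\prod_{j\geq1}(1-s/s_j)$ is entire of order at most $1/2$, and there is $C>0$ such that
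\[ |h(ix)|\geq C^{-1}|x|^{-\delta-1/2}e^{L\sqrt{|x|/2}}\qquad\text{for } x\in\R,\ |x|\geq 1. \]
\end{lemma}
\begin{proof}
The exponent of convergence of $(s_j)$ is at most $1/2$, which gives the first claim. Let $r_j=\pi^2(j+\delta)^2/L^2$. The hypothesis implies $s_j\leq r_j(1+Cj^{-2})$, so $|h(ix)|\geq C^{-1}\prod_j|1-ix/r_j|$. The product $\prod_j(1-s/r_j)$ equals
\[ \frac{\cos L\sqrt s}{1-4L^2s/\pi^2}\quad\text{if }\delta=\tfrac12,\qquad
\frac{\sin L\sqrt s}{L\sqrt s\,(1-L^2s/\pi^2)}\quad\text{if }\delta=1, \]
and the bound follows.
\end{proof}

\section{Proof of Theorem \ref{Tdim}}
\label{Sdim}

Write $\C^{n+1}=\C e_0\oplus\C^n$ and $J=\diag(-1,I_n)$. For $v\in\C^n$, let $A(v)=ve_0^T-e_0v^T$. We consider the system
\begin{equation}
\label{Esystem}
\Psi'=\lambda A(\Phi)\Psi,\qquad\text{that is,}\qquad f'=-\lambda\,\Phi\cdot Y,\quad Y'=\lambda f\Phi\quad\text{for }\Psi=(f,Y).
\end{equation}
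Let $P(z,\lambda)\in SO(n+1,\C)$ be its holomorphic fundamental solution with $P(0,\lambda)=I$, and let $H(\lambda)=P(2\pi,\lambda)$ be the monodromy. The matrix $\tilde P(z,\lambda)=\overline{P(z,\bar\lambda)}$ is antiholomorphic in $z$ and satisfies $\tilde P'=\lambda A(\bar\Phi)\tilde P$. Along the boundary, for $\lambda\neq\pm i$, define the reflection
\[ R=I-\frac{2ww^T}{1+\lambda^2},\qquad w=e_0+\lambda X. \]

\begin{lemma}
\label{LM}
The matrix $\tilde P^{-1}RP$ has a constant value $C_\pm(\lambda)$ on the line $t=\pm T$. The matrix $M=C_-^{-1}C_+\in SO(n+1,\C)$ commutes with $H$ and has the following properties.
\begin{enumerate}
\item[(i)] $M=I+O(\lambda^2)$ as $\lambda\to0$, and $C_\pm(0)=J$.
\item[(ii)] $M(-\lambda)=JM(\lambda)J$ and $\overline{M(\bar\lambda)}=C_+M^{-1}C_+^{-1}$.
\item[(iii)] Every minor of $M-I$ becomes entire after multiplication by $(1+\lambda^2)^2$.
\end{enumerate}
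\end{lemma}
\begin{proof}
Since $w'=\lambda A(X')w$, we have $R'=\lambda[A(X'),R]$. The matrix $A(X)$ generates the rotations of the plane spanned by $e_0$ and $X$. This plane contains $w$, so $A(X)$ anticommutes with $R$. Hence, by \eqref{Efb},
\[ (RP)'=\lambda\big(A(X')+i\rho A(X)\big)RP=\lambda A(\bar\Phi)RP, \]
and $\tilde P^{-1}RP$ is constant on each line. Periodicity of $R$ gives $C_\pm H=\tilde P(2\pi)C_\pm$, so $M$ commutes with $H$.

Let $F=\int_0^z\Phi\,dz$, so that $\Re F=X-X(0)$. Modulo $O(\lambda^2)$ we have $P=I+\lambda A(F)$ and $R=J(I-2\lambda A(X))$. Since $J$ anticommutes with every $A(v)$,
\[ C_\pm=J\big(I+\lambda A(F+\bar F-2X)\big)+O(\lambda^2)=J\big(I-2\lambda A(X(0))\big)+O(\lambda^2). \]
This proves (i). Replacing $\lambda$ by $-\lambda$ conjugates $P$, $\tilde P$ and $R$ by $J$, and $\overline{C_\pm(\bar\lambda)}=C_\pm(\lambda)^{-1}$. This proves (ii). Finally, $R$ is a rank one perturbation of $I$, so its minors have at most simple poles at $\pm i$. The minors of $M$ thus have at most double poles there, and those of $M-I$ are signed sums of these and $1$.
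\end{proof}

Set $M_z=P(z)MP(z)^{-1}$, and let $k$ be a square root of $a\lambda$.

\begin{lemma}
\label{Lgrowth}
For fixed $z$ and $|\lambda|\to\infty$, every minor of $M_z-I$ is $O\big(|\lambda|e^{4T(|\Re k|+|\Im k|)}\big)$. For real $k\to+\infty$,
\begin{equation}
\label{Etraces}
\tr H=e^{2\pi k}(1+O(1/k)),\qquad \tr M=e^{4Tk}(1+O(1/k)).
\end{equation}
\end{lemma}
\begin{proof}
Let $Z=\Phi/a$, $q=\frac12Z''\cdot Z''$ and $W=-Z''-qZ$. By Lemma \ref{Lhopf}, $Z\cdot W=Z'\cdot Z'=1$, and all other products among $Z,Z',W$ vanish. Solving $\nu'=-(\nu\cdot W')Z$ on the strip gives a holomorphic orthonormal frame $\nu_1,\dots,\nu_{n-3}$ of the orthogonal complement of these three vectors. With $\kappa_b=\nu_b\cdot W'$, we have $W'=qZ'+\sum_b\kappa_b\nu_b$.

Let $\Theta(z,k)$ be the matrix with columns $e_0,\ kZ,\ Z',\ k^{-1}W,\ \nu_1,\dots,\nu_{n-3}$, and define $\tilde\Theta$ in the same way from $\bar Z,\bar Z',\bar W,\bar\nu_b$. If $\Psi=\Theta\,(c_0,c_1,c_2,c_3,m)^T$, then \eqref{Esystem} becomes
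\[ c_0'=-kc_3,\quad c_1'=kc_0+\frac{qc_2+\kappa\cdot m}{k},\quad c_2'=-kc_1-\frac{qc_3}{k},\quad c_3'=kc_2,\quad m'=-\frac{c_3\kappa}{k}. \]
The coefficient matrix is $kA_0+O(1/k)$, locally uniformly in $z$. Here $A_0$ is constant, real and normal, and its nonzero eigenvalues are $\pm1,\pm i$, each simple. The system for $\tilde P$ has the same form in the frame $\tilde\Theta$.

We claim that at each boundary point
\begin{equation}
\label{Egauge}
\tilde\Theta^{-1}R\,\Theta=\diag(I_4,U)+O(1/k)
\end{equation}
with $U$ independent of $k$. Write $R=R_\infty-2\lambda^{-1}(e_0X^T+Xe_0^T)+O(\lambda^{-2})$, where $R_\infty=I-2XX^T$. By \eqref{Efb} and Lemma \ref{Lhopf}, $R_\infty e_0=e_0$, $R_\infty Z=\bar Z$ and $R_\infty Z'\equiv\bar Z'$ modulo $\bar Z$. As $R_\infty$ is orthogonal, $R_\infty\nu_b$ lies in the span of $\bar Z,\bar\nu_1,\dots,\bar\nu_{n-3}$, and $R_\infty W\equiv\bar W$ modulo $\bar Z^\perp$. Thus \eqref{Egauge} holds for $R_\infty$. The change of frame enlarges the second term of $R$ by a factor $O(k)$ and the third by a factor $O(k^2)$, and the claim follows.

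Let $z_\pm=\Re z\pm iT$. Then
\begin{equation}
\label{Efive}
M_z=\big[P(z)P(z_-)^{-1}\big]\,R(z_-)\,\big[\tilde P(z_-)\tilde P(z_+)^{-1}\big]\,R(z_+)\,\big[P(z_+)P(z)^{-1}\big].
\end{equation}
The brackets are transports along vertical segments of total length $4T$. In the frames $\Theta,\tilde\Theta$, each is generated by $ikA_0+O(1/k)$ with respect to arclength. On any exterior power, $ikA_0$ induces a normal operator whose eigenvalues have real part at most $|\Re k|+|\Im k|$. By Gronwall's inequality and \eqref{Egauge}, the minors of $\Theta^{-1}M_z\Theta$ are $O(e^{4T(|\Re k|+|\Im k|)})$. The minors of $\Theta^{\pm1}$ are $O(k)$, and the first assertion follows.

For $k>0$, Duhamel's formula shows that a vertical transport of length $\ell$ is $e^{i\ell kA_0}+O(e^{\ell k}/k)$ in these frames. With \eqref{Egauge} and \eqref{Efive}, this gives the formula for $\tr M$. Likewise the transport from $0$ to $2\pi$ is $e^{2\pi kA_0}+O(e^{2\pi k}/k)$. Since $\Theta(0)^{-1}\Theta(2\pi)=\diag(I_4,U_0)$ with $U_0$ independent of $k$, the formula for $\tr H$ follows.
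\end{proof}

Let $d$ be the maximal rank of $M(\lambda)-I$ for $\lambda\neq\pm i$. The next lemma is the main point of the proof.

\begin{lemma}
\label{Lzeros}
We have $d\geq4$. There are distinct $\lambda_1,\lambda_2,\ldots>0$ such that $M(\pm\lambda_j)-I$ has rank at most $d-2$ and
\[ 2T\sqrt{a\lambda_j}\leq\pi(j+1)+O(\lambda_j^{-1/2}). \]
\end{lemma}
\begin{proof}
Let $\lambda\geq0$, so that $R$ is real and $\bar C_\pm C_\pm=I$. Then $L_\pm=\{v:C_\pm v=-\bar v\}$ is an $H$-invariant real form of $\C^{n+1}$. A vector $v$ lies in $L_\pm$ exactly when $\Psi=Pv$ satisfies $R\Psi=-\bar\Psi$ on $t=\pm T$, that is,
\[ \Re\Psi=r(\theta)w,\qquad \Im\Psi\perp w\qquad\text{on }t=\pm T. \]
On $L_\pm$ the form $v\cdot v=|\Re\Psi|^2-|\Im\Psi|^2$ has signature $(1,n)$. If $v\in L_\pm$ is nonzero and null, $r$ never vanishes, so $H$ preserves each half of the null cone. Moreover $|\Im\Psi|=|r|\sqrt{1+\lambda^2}$, and the projection of $e_0$ to $w^\perp$ has length $\lambda/\sqrt{1+\lambda^2}$. Hence $f=\Psi\cdot e_0$ satisfies
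\begin{equation}
\label{Esector}
\Re f=r,\qquad|\Im f|\leq\lambda|r|\qquad\text{on }t=\pm T.
\end{equation}

Let $e^{2\pi y}$ be the spectral radius of $H$, so that $y=y(\lambda)\geq0$ is continuous and $y(0)=0$. Since $H$ is an orthochronous Lorentz transformation, when $y>0$ it has simple eigenvalues $e^{\pm2\pi y}$ with null eigenvectors, and its other eigenvalues are unimodular. By \eqref{Etraces},
\begin{equation}
\label{Ey}
y=\sqrt{a\lambda}+O(\lambda^{-1/2}).
\end{equation}
Let $(\lambda_*,\infty)$ be the unbounded component of $\{y>0\}$, and take $\lambda>\lambda_*$. The eigenline of $e^{2\pi y}$ contains vectors $v_\pm\in L_\pm$ with $r>0$, unique up to positive factors. Write $v_+=\zeta v_-$ and $f_\pm=Pv_\pm\cdot e_0$, and set
\[ I_\pm=\int_0^{2\pi}e^{-y\theta}f_\pm(\theta\pm iT)\,d\theta,\qquad \alpha=2Ty+\arg I_--\arg I_+. \]
By \eqref{Esector}, $I_\pm\neq0$ and $|\arg I_\pm|\leq\arctan\lambda$. So $\alpha$ is a continuous function on $(\lambda_*,\infty)$ with
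\begin{equation}
\label{Ealpha}
|\alpha-2Ty|\leq2\arctan\lambda<\pi.
\end{equation}
The function $e^{-yz}f_+=\zeta e^{-yz}f_-$ is periodic and holomorphic on the whole strip. Cauchy's theorem gives $e^{-iyT}I_+=\zeta e^{iyT}I_-$, so $\zeta=|\zeta|e^{-i\alpha}$. Therefore
\[ Mv_+=-C_-^{-1}\bar\zeta\bar v_-=\bar\zeta v_-=e^{2i\alpha}v_+. \]
Since $M$ is orthogonal and commutes with $H$, it acts by $e^{\pm2i\alpha}$ on the eigenlines of $e^{\pm2\pi y}$. It also preserves the orthogonal complement of the nondegenerate plane they span.

By \eqref{Ealpha}, $\limsup_{\lambda\downarrow\lambda_*}\alpha<\pi$ and $\alpha\to\infty$ as $\lambda\to\infty$. So for each $j\geq1$ there is $\lambda_j$ with $\alpha(\lambda_j)=\pi j$, and $2Ty(\lambda_j)<\pi(j+1)$. With \eqref{Ey}, this is the stated bound.

The function $e^{2i\alpha}$ is real analytic and nonconstant, so it differs from $1$ on a punctured neighborhood of $\lambda_j$. There $M-I$ has rank at most $d-2$ on the orthogonal complement above. By semicontinuity the same holds at $\lambda_j$, where $M-I$ vanishes on the plane. Lemma \ref{LM}(ii) gives the claim at $-\lambda_j$.

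Finally, by \eqref{Etraces}, for large $\lambda$ the matrix $M$ has a pair of reciprocal eigenvalues off the unit circle in addition to $e^{\pm2i\alpha}$. Thus $d\geq4$.
\end{proof}

Theorem \ref{Tdim} is contained in the following statement.

\begin{lemma}
\label{Ldim}
Either $n=3$, or $n=4$ and there is a holomorphic map $p$ from the strip to $\C^4$ with $p'=\Phi$ and $p\cdot\Phi=0$.
\end{lemma}
\begin{proof}
The $d\times d$ minors of $M_z-I$ vanish to order at least $2$ at $\pm\lambda_j$ by Lemma \ref{Lzeros}, and to order at least $2d$ at $0$ by Lemma \ref{LM}(i). After multiplication by $(1+\lambda^2)^2$ they are entire of order at most $1/2$, by Lemmas \ref{LM}(iii) and \ref{Lgrowth}. Apply Lemma \ref{Lproduct} to $(\lambda_j)$ with $L=2T\sqrt a$ and $\delta=1$. Then
\[ \Omega(z,\lambda)=\frac{(1+\lambda^2)^2\,\Lambda^d(M_z-I)}{\lambda^{2d}\,h(\lambda)^2h(-\lambda)^2} \]
is entire in $\lambda$. For large imaginary $\lambda$,
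\[ (1+\lambda^2)^2\Lambda^d(M_z-I)=O\big(|\lambda|^5e^{8T\sqrt{a|\lambda|/2}}\big),\qquad
|h(\lambda)h(-\lambda)|^2\geq C^{-1}|\lambda|^{-6}e^{8T\sqrt{a|\lambda|/2}}. \]
By (PL), $\Omega(z,\cdot)$ is a nonzero polynomial of degree at most $11-2d$. Hence $d\in\{4,5\}$.

As $M^T=M^{-1}$, the matrix $M-I$ and its transpose have the same image. Therefore $\Omega(0,\lambda)=b(\lambda)\,\omega(\lambda)\omega(\lambda)^T$, where $b$ is a nonzero polynomial and $\omega(\lambda)\in\Lambda^d\C^{n+1}$ is a nowhere vanishing polynomial which represents this image for generic $\lambda$. In particular $\omega(\lambda)$ is decomposable for all $\lambda$. Put $\omega(z,\lambda)=\Lambda^dP(z,\lambda)\,\omega(\lambda)$. This is entire in $\lambda$, and $\Omega(z,\lambda)=b(\lambda)\,\omega(z,\lambda)\omega(z,\lambda)^T$. So $\omega(z,\cdot)$ is a polynomial of degree at most $(11-2d)/2$:
\[ \omega(z,\lambda)=\omega_0+\lambda\omega_1(z),\qquad\text{with }\omega_1\equiv0\text{ if }d=5. \]
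Here $\omega_0$ is constant because $P(z,0)=I$. With $A(\Phi)$ acting as a derivation, \eqref{Esystem} gives
\begin{equation}
\label{Eomega}
\omega_1'=A(\Phi)\omega_0,\qquad A(\Phi)\omega_1=0.
\end{equation}
Let $V_0$ be the $d$-plane represented by $\omega_0$. By the first identity in Lemma \ref{LM}(ii), $J\omega(z,\lambda)=\pm\omega(z,-\lambda)$ with a fixed sign. By the second, $\bar V_0=C_+(0)V_0=JV_0=V_0$.

Suppose $\omega_1\equiv0$. By \eqref{Eomega}, $V_0$ is invariant under every $A(\Phi(z))$, and so also under $A(\bar\Phi(z))$. By fullness it is invariant under $A(v)$ for all $v\in\R^n$. These matrices generate $\mathfrak{so}(n+1)$, so $V_0=\C^{n+1}$ and $d=n+1$. Every element of $SO(5,\C)$ has the eigenvalue $1$, so $n=3$.

Otherwise $d=4$. Where $\omega_1(z)\neq0$, it represents a $4$-plane $V_1$, which is $A(\Phi(z))$-invariant by \eqref{Eomega}. The vectors $\omega_0,\omega_1$ are eigenvectors of $J$ with opposite eigenvalues, so one of $V_0,V_1$ contains $e_0$ and the other lies in $\C^n$. Since $\omega_0+\omega_1$ is decomposable, $\dim(V_0\cap V_1)=3$.

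If $V_1\subset\C^n$, invariance means $\Phi\perp V_1$. Then $\Phi$ is orthogonal to the fixed conjugation-invariant space $V_0\cap\C^n=V_0\cap V_1$, contrary to fullness. So $e_0\in V_1$, and
\[ \Phi=A(\Phi)e_0\in V_1\cap\C^n=V_0\cap V_1\subset V_0. \]
Fullness gives $V_0=\C^n$, so $n=4$. The Hodge dual of $\omega(z,\lambda)$ in $\C^5$ solves \eqref{Esystem} and is a constant multiple of $(1,\lambda p(z))$ for some $p$. This says that $p\cdot\Phi=0$ and $p'=\Phi$.
\end{proof}

\section{Proof of Theorem \ref{Tsym}}
\label{Ssym}

By Lemma \ref{Ldim} we may work in $\R^4$, regarding $\R^3$ as $\{x_1=0\}$. Identify $x\in\C^4$ with the matrix
\[ \begin{pmatrix}x_1+ix_2&-x_3+ix_4\\ x_3+ix_4&x_1-ix_2\end{pmatrix}, \]
whose determinant is $x\cdot x$. A bar on such a matrix still denotes conjugation of the vector $x$. For column vectors $\xi,\eta\in\C^2$ write $[\xi,\eta]=\xi_1\eta_2-\xi_2\eta_1$ and $\xi^*=(-\bar\xi_2,\bar\xi_1)$. Then $\xi^{**}=-\xi$, $[\xi,\xi^*]=|\xi|^2$, and
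\[ \overline{\xi\eta^T}=\xi^*\eta^{*T},\qquad(\xi\eta^T)\cdot(\hat\xi\hat\eta^T)=\tfrac12[\xi,\hat\xi][\eta,\hat\eta]. \]

Since $\Phi$ is null, locally $\Phi=\xi\eta^T$ with $\xi,\eta$ holomorphic, and $a^2=\det\Phi'=-[\xi,\xi'][\eta,\eta']$. We normalize by
\[ [\xi,\xi']=a,\qquad[\eta,\eta']=-a. \]
This determines $(\xi,\eta)$ up to sign, so the pair is defined on the whole strip. We have $\xi''=u_1\xi$ and $\eta''=u_2\eta$ with $u_1,u_2$ holomorphic and periodic. Put $u=\frac12(u_1+u_2)$ and $s_0=\frac12(u_1-u_2)$.

\begin{lemma}
\label{Lspinor}
The function $s_0$ is a real constant, and $s_0\neq0$ if $n=4$. With $c=(s_0^2+a^2/4)^{1/2}$, on the boundary we have $|\xi|^2=|\eta|^2=2|\rho|$ and
\begin{equation}
\label{Espinor}
\xi'=\Big(\gamma+\frac{is_0}{\rho}\Big)\xi+\frac{a}{2|\rho|}\xi^*,\qquad
\eta'=\Big(\gamma-\frac{is_0}{\rho}\Big)\eta-\frac{a}{2|\rho|}\eta^*,\qquad
u=\gamma'+\gamma^2-\frac{c^2}{\rho^2}.
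\end{equation}
\end{lemma}
\begin{proof}
If $n=3$, then $\Phi$ is traceless, so $\eta=\pm i(\xi_2,-\xi_1)$ and $s_0=0$. If $n=4$, take $p$ from Lemma \ref{Ldim} and define $\chi$ by $\chi^Tv=[\xi,pv]$ for $v\in\C^2$. From $p'=\xi\eta^T$ we get $\chi''=u_1\chi-a\eta$. From $p\cdot\Phi=0$ we get $\chi=b\eta$ for a function $b$. Since $\eta,\eta'$ are independent, these force $b'=0$ and $2bs_0=a$. So $s_0$ is a nonzero constant.

On the boundary write $\xi'=(\gamma+\mu)\xi+a|\xi|^{-2}\xi^*$ and $\eta'=(\gamma+\hat\mu)\eta-a|\eta|^{-2}\eta^*$. Then
\[ N=(\mu+\hat\mu)\,\xi\eta^T+a|\xi|^{-2}\xi^*\eta^T-a|\eta|^{-2}\xi\eta^{*T}. \]
As $N$ is real, $\hat\mu=-\mu$ and $|\xi|=|\eta|$. From $\frac12|\xi|^2|\eta|^2=\Phi\cdot\bar\Phi=2\rho^2$ we get $|\xi|^2=2|\rho|$. Differentiating this shows $\Re\mu=0$, say $\mu=im/\rho$ with $m$ real. Differentiating the expressions for $\xi'$ and $\eta'$ now gives
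\[ u\pm s_0=\gamma'+\gamma^2-\frac{m^2+a^2/4}{\rho^2}\pm\Big(m+\frac{im'}{\rho}\Big). \]
Thus $m=\Re s_0$ is constant, and so $s_0=m$.
\end{proof}

For $s\in\C$, let $E_s$ be the space of holomorphic solutions of Hill's equation $\varphi''=(u+s)\varphi$ on the strip. Let $\tilde E_s$ be the space of antiholomorphic solutions of $\varphi''=(\bar u+s)\varphi$. Along the boundary define
\[ \Dcal\varphi=\varphi''-u\varphi+i\rho(\varphi'-\gamma\varphi). \]
By \eqref{Espinor}, Hill's equation on a boundary line is equivalent to
\begin{equation}
\label{Epsi}
\psi'=\begin{pmatrix}-i\rho/2&1/\rho\\ s\rho-c^2/\rho&i\rho/2\end{pmatrix}\psi,\qquad
\psi=\frac{1}{\sqrt{|\rho|}}\begin{pmatrix}\varphi\\ \rho(\varphi'-\gamma\varphi)\end{pmatrix}.
\end{equation}
The equation defining $\tilde E_s$ is equivalent to the same system with $i,\gamma$ replaced by $-i,\bar\gamma$. Multiplying matrices, one checks that
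\[ S=\begin{pmatrix}s&i\\-ic^2&s\end{pmatrix} \]
takes solutions of the first system to solutions of the second, and that
\begin{equation}
\label{ES}
\det S=s^2-c^2,\qquad\begin{pmatrix}s&-i\\ ic^2&s\end{pmatrix}S=(s^2-c^2)I.
\end{equation}
The first component of $S\psi$ is $|\rho|^{-1/2}\Dcal\varphi$. Hence there are linear maps $S_\pm:E_s\to\tilde E_s$ determined by
\[ S_\pm\varphi=\Dcal\varphi\qquad\text{on }t=\pm T. \]
They commute with translation by $2\pi$ and multiply Wronskians by $s^2-c^2$. Let $G(s)=S_++S_-$. In terms of Cauchy data at any point, $G$ is an entire matrix function of $s$.

\begin{lemma}
\label{Lclosing}
The function $G(s)/(s^2-s_0^2)$ is entire.
\end{lemma}
\begin{proof}
Now let $F$ be a primitive of $\Phi$ with $F+\bar F=2X$. For $v_0,v_1\in\C^2$ put $\varphi=[\xi,v_0+Fv_1]$. Then
\[ \varphi'=[\xi',v_0+Fv_1],\qquad\varphi''-u\varphi=s_0\varphi-a\,\eta^Tv_1. \]
So these functions form a four-dimensional space, which is the kernel of $(\partial_z^2-u)^2-s_0^2$. On $t=\varepsilon T$, \eqref{Espinor} gives
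\[ \Dcal\varphi=-a\,\eta^Tv_1+\tfrac{i\varepsilon a}{2}[\xi^*,v_0+Fv_1]. \]
By \eqref{Efb}, $2X=i\rho^{-1}(\xi\eta^T-\xi^*\eta^{*T})$, so $[\xi^*,2Xv_1]=-2i\varepsilon\,\eta^Tv_1$. Substituting $F=2X-\bar F$, we find
\[ \Dcal\varphi=\varepsilon\cdot\tfrac{ia}{2}[\xi^*,v_0-\bar Fv_1]. \]
The right side is $\varepsilon$ times a single antiholomorphic function on the strip. So the antiholomorphic extensions of $\Dcal\varphi$ from the two boundary lines sum to zero.

The kernel above contains $E_{\pm s_0}$, so $G(\pm s_0)=0$. If $s_0=0$, it also contains $\partial_s\varphi_s|_{s=0}$ for any family $\varphi_s\in E_s$ with fixed Cauchy data. Since $\Dcal$ does not depend on $s$, in this case $\partial_sG(0)=0$ as well.
\end{proof}

\begin{lemma}
\label{Lzeros2}
The function $G$ is not identically zero. It vanishes at distinct points $s_1,s_2,\ldots>c$ with $2T\sqrt{s_j}\leq\pi(j+\frac12)+O(s_j^{-1/2})$.
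\end{lemma}
\begin{proof}
Let $s$ be real. For $s\neq\pm c$, the map $\varphi\mapsto\overline{S_+\varphi}$ is an antilinear bijection of $E_s$ commuting with the monodromy, so the monodromy has real trace. With $k=\sqrt s$, the vector $(\varphi,\varphi'/k)$ solves a system with matrix
\begin{equation}
\label{Escaled}
k\begin{pmatrix}0&1\\1&0\end{pmatrix}+O(1/k).
\end{equation}
So the trace is $e^{2\pi k}(1+O(1/k))$ as $s\to+\infty$. Let $(s_*,\infty)$ be the maximal interval of this form on which the trace exceeds $2$. There the monodromy has eigenvalues $e^{\pm2\pi y}$, with $y>0$ and $y=\sqrt s+O(s^{-1/2})$.

Let $\varphi$ be an eigenfunction for $e^{2\pi y}$. Then $\overline{S_\pm\varphi}=\nu_\pm\varphi$ for constants $\nu_\pm$, and $|\nu_\pm|^2=s^2-c^2$ by \eqref{ES}. Hence $s_*\geq c$, and $y\to0$ as $s\downarrow s_*$. Set
\[ I_\pm=\int_0^{2\pi}e^{-2y\theta}\,\big(\varphi\,\overline{\Dcal\varphi}\big)(\theta\pm iT)\,d\theta. \]
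Since $e^{-2yz}\varphi^2$ is periodic and holomorphic, $I_\pm=\nu_\pm e^{\pm2iyT}\int_0^{2\pi}e^{-2y\theta}\varphi(\theta)^2d\theta$. On the other hand, \eqref{Epsi} gives, on $t=\varepsilon T$,
\[ \Im\big(\varphi\,\overline{\Dcal\varphi}\big)=-|\rho|\Re(\psi_1\bar\psi_2)=-\frac{\varepsilon}{2s}\big(c^2|\psi_1|^2+|\psi_2|^2\big)'. \]
Integrating by parts,
\[ \Im I_\pm=\mp\frac ys\int_0^{2\pi}e^{-2y\theta}\big(c^2|\psi_1|^2+|\psi_2|^2\big)\,d\theta. \]
So we may take $\arg I_+\in(-\pi,0)$ and $\arg I_-\in(0,\pi)$. Then $\nu_-/\nu_+=e^{i\beta}$, where $\beta=4Ty+\arg I_--\arg I_+$ is continuous in $s$ and
\[ 4Ty<\beta<4Ty+2\pi. \]

For each $j\geq1$ there is therefore $s_j>s_*$ with $\beta(s_j)=(2j+1)\pi$, and $2Ty(s_j)<\pi(j+\frac12)$. At $s_j$ the map $S_-^{-1}S_+$ sends $\varphi$ to $-\varphi$. It has determinant $1$ and preserves both eigenlines of the monodromy, so it is $-I$. Thus $G(s_j)=0$. Where $e^{i\beta}\neq-1$ we have $G\varphi\neq0$.
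\end{proof}

\begin{proof}[Proof of Theorem \ref{Tsym}]
We first show that $u$ is real on the line $t=0$. For $\theta\in\R$ and $\varphi\in E_s$ write
\[ (G\varphi)(\theta)=G_1(\theta,s)\varphi(\theta)+G_2(\theta,s)\varphi'(\theta). \]
Let $k^2=s$ be large, and measure Cauchy data by the norm of $(\varphi,\varphi'/k)$. By \eqref{Escaled}, transport between $t=0$ and $t=\pm T$ has norm $O(e^{T|\Im k|})$, both in $E_s$ and in $\tilde E_s$. At the boundary, $\Dcal$ has norm $O(|s|)$. Hence
\[ |G_1|+|k||G_2|=O\big(|s|e^{2T|\Im k|}\big). \]
Apply Lemma \ref{Lproduct} to $(s_j)_{j\geq1}$ with $L=2T$ and $\delta=\frac12$, and put $g(s)=(s^2-s_0^2)h(s)$. By Lemmas \ref{Lclosing} and \ref{Lzeros2}, $G_1/g$ and $G_2/g$ are entire. On the imaginary axis they are $O(1)$ and $O(|s|^{-1/2})$ respectively. By (PL), $G_2=0$ and $G_1=b(\theta)g(s)$ for some smooth $b\not\equiv0$.

Fix $s\neq\pm c$ with $g(s)\neq0$. For every $\varphi\in E_s$, the function $b\varphi$ solves the equation of $\tilde E_s$ along $t=0$. Thus $b$ is a nonzero constant and $u=\bar u$ on that line. Consequently $u(\bar z)=\overline{u(z)}$.

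Next we compare the two boundary lines. Write $\rho_\pm(\theta),\gamma_\pm(\theta)$ for the values of $\rho,\gamma$ on $t=\pm T$. The formula $(K_\pm\varphi)(z)=(S_\pm\varphi)(\bar z)$ now defines endomorphisms of $E_s$, with
\[ K_++K_-=bg(s)I,\qquad\det K_\pm=s^2-c^2. \]
It follows that $\tr K_+=bg(s)$, and so $K_-K_+=(s^2-c^2)I$ by the Cayley--Hamilton theorem. Let $\chi=K_+\varphi$. Computing $(s^2-c^2)\varphi(\theta+iT)$ once from this identity and once from \eqref{ES}, we obtain
\[ s\chi+i\rho_-(\chi'-\gamma_-\chi)=s\chi-i\rho_+(\chi'-\bar\gamma_+\chi)\qquad\text{at }\theta-iT. \]
As $\chi\in E_s$ is arbitrary, $\rho_-=-\rho_+$ and $\gamma_-=\bar\gamma_+$.

By \eqref{Espinor}, the functions $\xi(\theta+iT)$ and $\xi^*(\theta-iT)$ now have the same norm and solve the same first order equation. This equation is $SU(2)$-invariant, so $\xi^*(\theta-iT)=U_1\xi(\theta+iT)$ for a constant $U_1\in SU(2)$. Similarly $\eta^*(\theta-iT)=U_2\eta(\theta+iT)$. The map $\mathcal R:x\mapsto U_1xU_2^T$ belongs to $SO(4)$, and
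\[ \overline{\Phi(\bar z)}=\mathcal R\Phi(z) \]
on $t=T$, hence everywhere. So $X(\bar z)-\mathcal RX(z)$ is constant. Taking imaginary parts on $t=T$ and using \eqref{Efb} shows that the constant is zero.

Thus $\mathcal R$ restricts to an involution of the span $\R^n$ of the image of $X$. Its fixed space $\Pi\subset\R^n$ contains the immersed closed curve $X(\cdot,0)$, so $\dim\Pi\geq2$. Its $(-1)$-eigenspace contains $X_t(\theta,0)\neq0$. This gives $\dim\Pi=2$ when $n=3$. It does so when $n=4$ as well, because $\det\mathcal R=1$.
\end{proof}

\section{Proof of Theorem \ref{Tmain}}
\label{Smain}

Suppose now that $\Sigma$ is embedded and full. Choose coordinates so that the plane $\Pi$ of Theorem \ref{Tsym} is the $x_1x_2$-plane. Along $t=0$ we have $X_\theta\in\Pi$ and $X_t\in\Pi^\perp$, so
\[ \Phi=\ell\,(\cos\vartheta_1,\ \sin\vartheta_1,\ -i\cos\vartheta_2,\ -i\sin\vartheta_2),\qquad\ell=|X_\theta|, \]
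where $\vartheta_2$ is constant if $n=3$. By Lemma \ref{Lhopf},
\begin{equation}
\label{Eangles}
(\vartheta_1')^2-(\vartheta_2')^2=a^2/\ell^2>0.
\end{equation}
The curve $\Gamma_0=X(\cdot,0)$ is a simple closed plane curve with tangent angle $\vartheta_1$. So $\vartheta_1$ changes by $\pm2\pi$ over a period, and $\Gamma_0$ is strictly convex by \eqref{Eangles}.

\begin{lemma}
\label{Lthree}
We have $n=3$.
\end{lemma}
\begin{proof}
Suppose $n=4$. By \eqref{Eangles}, $\vartheta_2$ changes by less than $2\pi$ over a period, so it is periodic. Hence $\vartheta_1\pm\vartheta_2$ are strictly monotone, and each changes by $2\pi$ in absolute value over a period. From $\Phi=\xi\eta^T$ we read off
\[ \xi_1/\xi_2=ie^{i(\vartheta_1-\vartheta_2)},\qquad\eta_1/\eta_2=-ie^{i(\vartheta_1+\vartheta_2)}\qquad\text{on }t=0. \]
So $[\xi(0),\xi(\theta)]$ and $[\eta(0),\eta(\theta)]$ both have consecutive zeros at $0$ and $2\pi$. They solve $\varphi''=(u+s_0)\varphi$ and $\varphi''=(u-s_0)\varphi$ respectively. They are real, since $u$ is real on $t=0$ and their Cauchy data at $0$ are real. As $s_0\neq0$ by Lemma \ref{Lspinor}, this contradicts Sturm's comparison theorem.
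\end{proof}

At this point Theorem \ref{Tmain} follows from a theorem of Seo (Theorem 1.2, \cite{Seo}), which covers embedded annuli in $B^3$ with a plane of symmetry disjoint from the boundary. We include a short direct argument.

\begin{proof}[Proof of Theorem \ref{Tmain}]
By Theorem \ref{TFS} and Lemma \ref{Lthree}, it is enough to show that $\sigma_1=1$ when $\Sigma\subset B^3$ and $R_\Pi$ is the reflection $x_3\mapsto-x_3$. If $x_3(z)=0$ then $X(z)=X(\bar z)$, so $t=0$ by embeddedness. We may thus assume $x_3>0$ for $t>0$. Let $\Sigma_+=\{t\geq0\}$ and $\Gamma_1=\{t=T\}$, and on $H^1(\Sigma_+)$ define
\[ Q(v,\varphi)=\int_{\Sigma_+}\nabla v\cdot\nabla\varphi-\int_{\Gamma_1}v\varphi,\qquad Q(v)=Q(v,v). \]
Since $\Sigma$ meets $\Pi$ orthogonally, integration by parts gives
\begin{equation}
\label{EQ}
Q(x_1,\varphi)=Q(x_2,\varphi)=0,\qquad Q(x_3,\varphi)=-\int_{\Gamma_0}\varphi.
\end{equation}
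The function $x_3$ is a positive eigenfunction of the Steklov problem on $\Sigma_+$ with Dirichlet condition on $\Gamma_0$, so it spans the lowest eigenspace. Thus $Q\geq0$ on functions vanishing on $\Gamma_0$, with equality only on $\R x_3$.

We claim that $Q\geq0$ on $\Hcal=\{v\in H^1(\Sigma_+):\int_{\Gamma_0}v=0\}$. Suppose not, and minimize $Q(v)$ over $v\in\Hcal$ with $\int_{\Gamma_0}v^2=1$. By \eqref{EQ} we may add multiples of $x_3$, and so take a minimizing sequence with $Q(v_m)<0$ and $\int_{\Gamma_1}v_mx_3=0$. This sequence is bounded in $H^1$. Otherwise, after normalization in $L^2(\Gamma_1)$, a subsequence would converge weakly to a nonzero function which vanishes on $\Gamma_0$, is orthogonal to $x_3$ on $\Gamma_1$, and has $Q\leq0$.

So there is a minimizer $v$, with $\mu=Q(v)<0$. Adding a multiple of $x_3$ removes the Lagrange multiplier of the constraint $\int_{\Gamma_0}v=0$. Then
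\[ Q(v,\varphi)=\mu\int_{\Gamma_0}v\varphi\qquad\text{for all }\varphi\in H^1(\Sigma_+). \]
Thus $v$ is smooth, and by \eqref{EQ} it is orthogonal on $\Gamma_0$ to $1,x_1,x_2$. Since $\Gamma_0$ is strictly convex, any two of its points are exactly the sign changes of some affine function. Hence $v$ changes sign at least four times on $\Gamma_0$.

By the Jordan curve theorem, at least three nodal domains of $v$ meet $\Gamma_0$. Some nontrivial combination $\hat v$ of the restrictions of $v$ to two of them, extended by zero, lies in $\Hcal$. It satisfies $Q(\hat v)=\mu\int_{\Gamma_0}\hat v^2$, so a multiple of it is a minimizer. In particular $\hat v$ is harmonic. But it vanishes on the third domain, which contradicts unique continuation. This proves the claim.

If $\sigma_1<1$, there is a corresponding eigenfunction $v$ which is odd or even under $R_\Pi$. If $v$ is odd, it vanishes on $\Gamma_0$ and $Q(v)<0$. If $v$ is even, $Q$ is negative definite on the span of $1$ and $v$, which meets $\Hcal$ nontrivially. Both cases contradict the claim, so $\sigma_1=1$.
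\end{proof}

\begin{thebibliography}{99}

\bibitem{BLPT} G. Bor, M. Levi, R. Perline and S. Tabachnikov, \emph{Tire tracks and integrable curve evolution}, Int. Math. Res. Not. IMRN (2020).

\bibitem{CG} O. Chodosh and M. Gianocca, preprint on the first Steklov eigenvalue of embedded genus zero free boundary minimal surfaces in $B^3$ (2026), as cited in \cite{PZ,Zhao}.

\bibitem{FHM} I. Fern\'andez, L. Hauswirth and P. Mira, \emph{Free boundary minimal annuli immersed in the unit ball}, Arch. Ration. Mech. Anal. 247 (2023); arXiv:2208.14998.

\bibitem{FL} A. Fraser and M. Li, \emph{Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary}, J. Differential Geom. 96 (2014), 183--200.

\bibitem{FSa} A. Fraser and P. Sargent, \emph{Existence and classification of $S^1$-invariant free boundary annuli and M\"obius bands in $\mathbb B^n$}, arXiv:1910.03238.

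\bibitem{FSdisk} A. Fraser and R. Schoen, \emph{Uniqueness theorems for free boundary minimal disks in space forms}, Int. Math. Res. Not. IMRN (2015), 8268--8274.

\bibitem{FS} A. Fraser and R. Schoen, \emph{Sharp eigenvalue bounds and minimal surfaces in the ball}, Invent. Math. 203 (2016), 823--890.

\bibitem{KaM} N. Kapouleas and P. McGrath, \emph{Free boundary minimal annuli immersed in the unit 3-ball}, arXiv:2212.09680.

\bibitem{KS} M. Kilian and G. Smith, \emph{On the elliptic sinh-Gordon equation with Durham boundary conditions}, arXiv:2003.11501.

\bibitem{KM} R. Kusner and P. McGrath, \emph{On Steklov eigenspaces for free boundary minimal surfaces in the unit ball}, Amer. J. Math. 146 (2024); arXiv:2011.06884.

\bibitem{Levin} B. Ya. Levin, \emph{Lectures on Entire Functions}, Transl. Math. Monogr. 150, Amer. Math. Soc., 1996.

\bibitem{LM} V. Lima and A. Menezes, \emph{A two-piece property for free boundary minimal surfaces in the ball}, Trans. Amer. Math. Soc. 374 (2021).

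\bibitem{McGrath} P. McGrath, \emph{A characterization of the critical catenoid}, Indiana Univ. Math. J. 67 (2018); arXiv:1603.04114.

\bibitem{Nitsche} J. C. C. Nitsche, \emph{Stationary partitioning of convex bodies}, Arch. Rational Mech. Anal. 89 (1985), 1--19.

\bibitem{PZ} D. Parise and J. J. Zhu, \emph{Uniqueness of free boundary minimal annuli}, arXiv:2609.17512.

\bibitem{Seo} D.-H. Seo, \emph{Sufficient symmetry conditions for free boundary minimal annuli to be the critical catenoid}, arXiv:2112.11877.

\bibitem{Sklyanin} E. K. Sklyanin, \emph{Boundary conditions for integrable equations}, Funct. Anal. Appl. 21 (1987), 164--166.

\bibitem{Zhao} Y. Zhao, \emph{A spinorial proof of rigidity for free boundary minimal annuli}, arXiv:2612.35483.

\end{thebibliography}

\end{document}
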